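\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\doc}{\noindent{\bf Proof. }}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\rd{\R^d}
\def\A{\mathcal{A}}
\def\HH{\mathcal{H}}
\def\e{\varepsilon}
\def\pa{\partial}
\def\n{\nabla}
\def\Om{\Omega}
\def\re{{\rm Re}\,}
\def\dom{{\rm dom}\,}
\def\dist{{\rm dist}}
\def\supp{{\rm supp}\,}
\def\mm{\mathfrak{m}}

\begin{document}
\title{Resolvent estimates on the spectrum and uniform boundary control
for higher-order operators with periodic coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{footnotesize}
Let $A_\e$ be a self-adjoint elliptic operator of order $2m$ with measurable
$\e$-periodic coefficients and Dirichlet conditions in a bounded Lipschitz domain.
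We prove Rellich type estimates for $A_\e-\lambda$ that are uniform in $\e$ and in
$\lambda\in[0,\delta\e^{-2m}]$. This range is sharp in order. Consequently, periodic
wave and plate equations are uniformly controllable from the boundary at all
wavelengths larger than a fixed multiple of the period. This answers the low-frequency
form of a question of J.-L. Lions in every dimension. For $m=1$ and $d\ge2$, the ranges
known before were $\lambda\lesssim\e^{-1}$ for eigenfunctions and
$\lambda\lesssim\e^{-2/3}$ for control. The proof uses one-sided difference operators
whose step is a period.
\end{footnotesize}
\bigskip

\section{Introduction}

In a bounded Lipschitz domain $\Om\subset\rd$, $d\ge2$, let
\begin{equation}\label{1.1}
A_\e=D^*a(x/\e)D,\qquad D=\n^m,\qquad \e\in(0,1),
\end{equation}
be the self-adjoint operator of order $2m$ with Dirichlet conditions. The tensor $a$ is
measurable, 1-periodic, bounded and positive definite, and systems are allowed. For
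$m=1$ this is the operator of acoustics; for $m=2$ it describes a clamped composite plate.

For small $\e$, the operator $A_\e$ is close to a homogenized operator $\hat A$ with
constant coefficients \cite{ZKOK}. In the whole space,
\[
\|(A_\e+1)^{-1}-(\hat A+1)^{-1}\|_{L^2\to L^2}\le C\e
\]
by \cite{V}, \cite{P16}. For $m=2$, Pastukhova \cite{P21} reduced the error to $O(\e^3)$
by adding correctors and replacing $\hat A$ with an operator $\hat A+\e B$ of fifth order.
For smooth bounded domains, Suslina \cite{Su} approximated $(A_\e-\zeta)^{-1}$ and traced
the dependence of the error on $\zeta$.

Such estimates degenerate as the spectral parameter approaches the spectrum, whereas
vibrations of the medium are governed by its real values. For constant coefficients,
the Rellich identity \cite{R} supplies a substitute for the resolvent bound on the
spectrum: if $\lambda\ge0$ and $k=(1+\lambda)^{1/2m}$, then
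\begin{equation}\label{1.2}
\begin{split}
\|Du\|_{L^2(\Om)}&\le C\big(k^{1-m}\|(\hat A-\lambda)u\|_{L^2(\Om)}+\|Du\|_{L^2(\pa\Om)}\big),\\
\|Du\|_{L^2(\pa\Om)}&\le C\big(k^{1-m}\|(\hat A-\lambda)u\|_{L^2(\Om)}+\|Du\|_{L^2(\Om)}\big).
\end{split}
\end{equation}
We ask up to what frequency $A_\e$ obeys (\ref{1.2}) uniformly in $\e$. Two forms of this
question have been studied, both for $m=1$.

The first concerns normalized eigenfunctions. For Lipschitz coefficients and smooth domains,
Kenig, Lin and Shen \cite{KLS} proved
\begin{equation}\label{1.3}
c\lambda\le\int_{\pa\Om}|\n u|^2\,dS\le C\lambda\qquad\text{for }\lambda\le\delta\e^{-1},
\end{equation}
the lower bound being obtained for scalar equations. Between $\e^{-1}$ and $\e^{-2}$ their
upper bound is $C\lambda(1+\e\lambda)$.

The second concerns the equation $u''+A_\e u=0$ and the observability inequality
\begin{equation}\label{1.4}
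\|u'(0)\|_{L^2(\Om)}^2+\|\n u(0)\|_{L^2(\Om)}^2\le C\int_0^T\!\!\int_{\pa\Om}|\n u|^2\,dS\,dt,
\end{equation}
which is equivalent to exact boundary controllability. Lions \cite{L} asked how the
controls behave as $\e\to0$. Avellaneda, Bardos and Rauch \cite{ABR} showed that waves of
length comparable to $\e$ destroy the uniformity of (\ref{1.4}), so high frequencies have to
be excluded. In dimension one it suffices to exclude the eigenvalues $\lambda>\delta\e^{-2}$;
see \cite{C}, \cite{CZ}. Lebeau \cite{Le} reached this range in any dimension for interior
observation of the scalar equation with a smooth oscillating density and a non-oscillating
Laplacian. For the operator (\ref{1.1}) with $d\ge2$, the best result known to us is that of Lin and
Shen \cite{LS}: for Lipschitz coefficients and smooth domains, (\ref{1.4}) is uniform on the
eigenfunctions with
\begin{equation}\label{1.5}
\lambda\le\delta\e^{-2/3}.
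\end{equation}

The proofs of (\ref{1.3}) and (\ref{1.5}) compare $A_\e$ with $\hat A$. One should not expect
a comparison of finite order, even one refined as in \cite{P21}, to reach $k\sim\e^{-1}$.
Indeed, it perturbs the equation by $(\e k)^Nk^{2m}$ for some $N$, while (\ref{1.2}) tolerates
only a small multiple of $k^{2m-1}$.

Our aim is to prove (\ref{1.2})--(\ref{1.4}) for the operators (\ref{1.1}) of any order in
the range
\[
\lambda\le\delta\e^{-2m}.
\]
When the boundary term is understood in a suitable weak sense, no smoothness of the
coefficients is needed and the domain may be Lipschitz. The results are stated in Theorems
\ref{th1}--\ref{th4}, and the sharpness of the range is shown in Section 7.

\section{The statement of the problem}

{\bf 2.1.} Functions take values in $\C^n$, so that $Du=\n^mu$ is a symmetric tensor of rank
$m$ with entries in $\C^n$. A dot denotes the Hermitian product of vectors or tensors. We
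write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and the inner product of $L^2(\rd)$, and use
the same brackets for the pairing of $H^{-m}(\rd)$ with $H^m(\rd)$. The Fourier transform
$u\mapsto\hat u$ is unitary, and $\|Du\|=\||\xi|^m\hat u\|$. Functions given on $\Om$ are
extended by zero.

Let $a(y)$ be a measurable 1-periodic function whose values are Hermitian operators on
symmetric tensors, with
\begin{equation}\label{2.1}
\mu|\zeta|^2\le a(y)\zeta\cdot\zeta\le\mu^{-1}|\zeta|^2,\qquad \mu>0 .
\end{equation}
Put $a_\e(x)=a(x/\e)$. The operator $A_\e$ in $L^2(\Om)$ is defined by the form
$(a_\e Du,Dv)$ on $H^m_0(\Om)$. The same form on $H^m(\rd)$ defines
$\A_\e:H^m(\rd)\to H^{-m}(\rd)$.

The homogenized tensor is given by
\begin{equation}\label{2.2}
\hat a\zeta\cdot\zeta=\min_{w\in H^m_{\rm per}(Y)}\int_Ya(\zeta+Dw)\cdot(\zeta+Dw)\,dy,
\qquad Y=[0,1)^d,
\end{equation}
and satisfies (\ref{2.1}). From homogenization theory we use only the following
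qualitative theorem (see \cite{ZKOK}, and \cite{NSX} for systems).

\smallskip\noindent
(H) {\it Let $U$ be a bounded open set, $\e_j\to0$ and $a_j(x)=a(x/\e_j+y_j)$. If
$u_j\rightharpoonup u$ in $H^m(U)$ and $D^*a_jDu_j$ converges in $L^2(U)$, then
$a_jDu_j\rightharpoonup\hat aDu$ in $L^2(U)$.}

\bigskip
{\bf 2.2.} For measurable coefficients $Du$ has no trace. We observe instead the
{\it reaction of the boundary}
\[
N_\e u=\A_\e u-A_\e u\in H^{-m}(\rd),\qquad u\in\dom A_\e .
\]
This distribution is supported on $\pa\Om$ and vanishes on $H^m_0(\Om)$. Introduce the
mutually dual norms
\[
\|v\|_\pm^2=\int_{\rd}(\e^{-2}+|\xi|^2)^{\pm m}|\hat v|^2\,d\xi .
\]
The norm $\|v\|_+$ is equivalent to $\sum_{j\le m}\e^{j-m}\|\n^jv\|$, uniformly in $\e$.
For a relatively open set $\Gamma\subset\pa\Om$, define the Hilbert seminorm
\begin{equation}\label{2.3}
[u]_\Gamma=\e^{-1/2}\sup\big\{|(N_\e u,\varphi)|:\ \|\varphi\|_+\le1,\
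\supp\varphi\cap\pa\Om\subset\Gamma\big\}.
\end{equation}
In particular, $[u]_{\pa\Om}=\e^{-1/2}\|N_\e u\|_-$. Let $\nu$ be the outer normal. If
$m=1$, then $N_\e u$ is the conormal derivative and
$\|\varphi\|_{L^2(\pa\Om)}\le C\e^{1/2}\|\varphi\|_+$. Hence
\begin{equation}\label{2.4}
[u]_\Gamma\le C\|\nu\cdot a_\e\n u\|_{L^2(\Gamma)}\qquad(m=1).
\end{equation}

We impose on $\Gamma$ the usual condition of the multiplier method.

\smallskip\noindent
(G) {\it There are $x_0\in\rd$, $c_0>0$ and a compact set $\Gamma_0\subset\Gamma$ such that
$(x-x_0)\cdot\nu\le-c_0$ almost everywhere on $\pa\Om\setminus\Gamma_0$.}

\smallskip\noindent
It always holds for $\Gamma=\pa\Om$. In a $C^1$ domain it holds whenever $\Gamma$ contains all
boundary points with $(x-x_0)\cdot\nu\ge0$.

\begin{theorem}\label{th1}
Let $\Om$ be a bounded Lipschitz domain and assume {\rm(G)}. There are $\delta,C>0$,
depending only on $d,m,n,\mu,\Om,\Gamma$, with the following property. If $\lambda\ge0$,
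$k=(1+\lambda)^{1/2m}$ and $\e k\le\delta$, then for all $u\in\dom A_\e$
\begin{align}
\|Du\|+k^m\|u\|&\le C\big(k^{1-m}\|(A_\e-\lambda)u\|+[u]_\Gamma\big),\label{2.5}\\
[u]_{\pa\Om}&\le C\big(k^{1-m}\|(A_\e-\lambda)u\|+\|Du\|\big).\label{2.6}
\end{align}
\end{theorem}

{\bf 2.3.} To return to ordinary traces, we assume that

\smallskip\noindent
(S) {\it $a$ is Lipschitz continuous and $\pa\Om$ is of class $C^{m+1}$.}

\smallskip\noindent
Then $\dom A_\e\subset H^{m+1}(\Om)$, and the traces below are taken from inside $\Om$.

\begin{theorem}\label{th2}
Under {\rm(G)} and {\rm(S)}, Theorem \ref{th1} remains true with $\|Du\|_{L^2(\Gamma)}$ and
$\|Du\|_{L^2(\pa\Om)}$ in place of $[u]_\Gamma$ and $[u]_{\pa\Om}$, the constants now
depending also on $a$. In particular, there are $\delta,c,C>0$ such that every normalized
eigenfunction of $A_\e$ with eigenvalue $\lambda\le\delta\e^{-2m}$ satisfies
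\[
c\lambda\le\int_\Gamma|Du|^2\,dS\le\int_{\pa\Om}|Du|^2\,dS\le C\lambda .
\]
\end{theorem}

{\bf 2.4.} Let $\HH_\e(\delta)$ be the span of the eigenfunctions of $A_\e$ with eigenvalues
at most $(\delta/\e)^{2m}$. Consider the equation and the conserved energy
\begin{equation}\label{2.7}
u''+A_\e u=0,\qquad E=\|u'\|^2+(a_\e Du,Du).
\end{equation}
Put $T_0=0$ if $m\ge2$. If $m=1$, put $T_0=2R$, where $R$ is the least number such that
\[
\Big|\sum_{i=1}^d(x-x_0)_i\,\zeta_i\Big|^2\le R^2\,\hat a\zeta\cdot\zeta
\qquad\text{for all }x\in\Om,\ \zeta=(\zeta_1,\dots,\zeta_d)\in(\C^n)^d .
\]
For a real scalar equation, $T_0$ is the classical control time of \cite{L} for the
homogenized wave equation.

\begin{theorem}\label{th3}
Let $\Om$ be a bounded Lipschitz domain, assume {\rm(G)}, and let $T>T_0$. There are
$\delta,c,C>0$, independent of $\e$, such that every solution of (\ref{2.7}) with values in
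$\HH_\e(\delta)$ satisfies
\begin{equation}\label{2.8}
cE\le\int_0^T[u]_\Gamma^2\,dt\le\int_0^T[u]_{\pa\Om}^2\,dt\le CE .
\end{equation}
Under {\rm(S)}, the same holds with $\|Du\|_{L^2(\Gamma)}$ and $\|Du\|_{L^2(\pa\Om)}$ in
place of the two seminorms.
\end{theorem}

The corresponding control problem is
\begin{equation}\label{2.9}
\begin{gathered}
y''+D^*a_\e Dy=0\ \text{ in }(0,T)\times\Om,\qquad (y,y')|_{t=0}=(y_0,y_1),\\
\pa_\nu^jy=0\ \ (0\le j\le m-2),\qquad \pa_\nu^{m-1}y=v\,1_\Gamma\quad\text{on }(0,T)\times\pa\Om .
\end{gathered}
\end{equation}
It is understood by transposition; see (\ref{6.6}).

\begin{theorem}\label{th4}
Assume {\rm(G)} and {\rm(S)}, let $T$ and $\delta$ be as in Theorem \ref{th3}, and let
$(y_0,y_1)\in L^2(\Om)\times H^{-m}(\Om)$.

{\rm(i)} There are controls $v_\e$ for which $y(T)$ and $y'(T)$ are orthogonal to
$\HH_\e(\delta)$ and
\[
\|v_\e\|_{L^2((0,T)\times\Gamma)}\le C\big(\|y_0\|_{L^2(\Om)}+\|y_1\|_{H^{-m}(\Om)}\big),
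\]
where $C$ does not depend on $\e$.

{\rm(ii)} Let $v\in L^2((0,T)\times\Gamma)$ be any control that brings the homogenized
problem to rest at time $T$. Then $v$ is the strong $L^2$-limit, as $\e\to0$, of controls
for which $y(T)$ and $y'(T)$ are orthogonal to $\HH_\e(\delta)$.
\end{theorem}

The paper is arranged as follows. Section 3 is auxiliary and introduces the difference
operators. Theorem \ref{th1} is proved in Section 4, Theorem \ref{th2} in Section 5, and
Theorems \ref{th3} and \ref{th4} in Section 6. Section 7 discusses sharpness and the origin
of the method.

\section{Difference operators}

{\bf 3.1. Periodic multipliers.} For $l\in\Z^d$, the shift $\tau_lv(x)=v(x-\e l)$ commutes
with $D$ and with multiplication by $a_\e$. By Fej\'er summation, so does every Fourier
multiplier with a bounded, scalar, $(2\pi/\e)\Z^d$-periodic symbol.

We also recall the Floquet decomposition for $\e=1$. For $\xi\in[-\pi,\pi]^d$, put
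\[
v_\xi(y)=\sum_{q\in\Z^d}\hat v(\xi+2\pi q)e^{2\pi iq\cdot y}.
\]
Then $\|v\|^2_{H^{\pm m}(\rd)}$ is equivalent to $\int\|v_\xi\|^2_{H^{\pm m}_{\rm per}(Y)}d\xi$,
and a periodic multiplier acts on $v_\xi$ as a scalar. Moreover, $(\A_1v)_\xi=\A(\xi)v_\xi$,
where $\A(\xi)$ is obtained from $\A_1$ by replacing $\n$ with $\n+i\xi$. For a periodic
function $w$ with Fourier coefficients $w_q$,
\begin{equation}\label{3.1}
\mu\sum_q|\xi+2\pi q|^{2m}|w_q|^2\le(\A(\xi)w,w)_{L^2(Y)}\le\mu^{-1}\sum_q|\xi+2\pi q|^{2m}|w_q|^2 .
\end{equation}

{\bf 3.2. A one-sided difference derivative.} Fix a smooth, real, even, $2\pi$-periodic
function $\beta\not\equiv0$ that vanishes on $[-1,1]$. Write
\[
\beta^2(t)=b_0+2\sum_{p\ge1}b_p\cos pt,\qquad \sigma(t)=-2\sum_{p\ge1}b_p\sin pt .
\]
Here $b_0>0$ and the $b_p$ decay rapidly. Since $\beta(0)=0$, we have
$\beta^2=-2\sum_{p\ge1}b_p(1-\cos pt)$, and therefore
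\[
\sigma'(0)=-2\sum_{p\ge1}p\,b_p=\frac1{2\pi}\int_{-\pi}^{\pi}\frac{\beta^2(t)}{1-\cos t}\,dt>0 .
\]
We normalize $\beta$ by $\sigma'(0)=1$. For $l\in\Z^d\setminus\{0\}$, let $\beta_l$ and $\n_l$ be
the multipliers with symbols $\beta(\e l\cdot\xi)$ and $i\e^{-1}\sigma(\e l\cdot\xi)$. The
operator $\n_l$ is a skew-adjoint approximation of $\pa_l=l\cdot\n$, and $\n_{-l}=-\n_l$. The
construction is designed so that
\begin{equation}\label{3.2}
\beta_l^2+\e\n_l=b_0+2\sum_{p\ge1}b_p\tau_l^p
\end{equation}
contains shifts in one direction only, while its symmetric part $\beta_l^2$ is nonnegative
and annihilates all frequencies $|\xi|\le(\e|l|)^{-1}$.

For $\vartheta\in(0,1]$, let $S$ be the multiplier whose symbol is the indicator of
$\{|\e\xi|\le\vartheta\}$. Let $\rho_\e$ be the multiplier with symbol
$\rho_\e(\xi)=\dist(\e\xi,2\pi\Z^d)$.

\begin{lemma}\label{lem31}
Let $\psi\in C_0^\infty(\rd)$ be real, $M=\psi\n_l\psi$ and $M^0=\psi\pa_l\psi$. For
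$u\in H^m(\rd)$ and real $\lambda$,
\begin{gather}
\re((\A_\e-\lambda)u,Mu)=\re(a_\e Du,[D,M]u),\label{3.3}\\
\|Mu\|\le C\|u\|_{H^1},\qquad\|[D,M]u\|\le C\|u\|_{H^m},\label{3.4}\\
\|Mu-M^0Su\|+\|[D,M]u-[D,M^0]Su\|\le C_\vartheta\big(\e\|u\|_{H^m}+\|\rho_\e Du\|\big).\label{3.5}
\end{gather}
\end{lemma}
\doc
The operator $M$ is skew-adjoint and commutes with $a_\e$. Hence $\re(u,Mu)=0$ and
$\re(a_\e Du,MDu)=0$, which gives (\ref{3.3}).

By the Leibniz rule, $Mu$ and the components of $[D,M]u$ are sums of terms
$\varphi_1\n_l(\varphi z)$, where $\varphi_1,\varphi\in C_0^\infty$ and $z=\pa^\alpha u$,
$|\alpha|\le m-1$. The same formulas hold for $M^0$, with $\pa_l$ in place of $\n_l$.
As $|\sigma(t)|\le C|t|$, we get (\ref{3.4}).

To prove (\ref{3.5}), write
\[
\n_l(\varphi z)-\pa_l(\varphi Sz)=\varphi(\n_l-\pa_lS)z+\big([\n_l,\varphi]-(\pa_l\varphi)\big)z+(\pa_l\varphi)(1-S)z .
\]
We have $\n_l=\e^{-1}\sum_{p\in\Z}c_p\tau_l^p$ with rapidly decaying $c_p$ and $\sum pc_p=-1$.
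Thus $[\n_l,\varphi]z=\e^{-1}\sum c_p(\tau_l^p\varphi-\varphi)\tau_l^pz$. Taylor's formula for
$\varphi$ and the bound $\|\tau_l^pz-z\|\le C|p|\e\|\n z\|$ show that the second term has norm
at most $C\e\|z\|_{H^1}$. The third has norm at most $C_\vartheta\e\|\n z\|$.

The symbol of $\n_l-\pa_lS$ is bounded by $C_\vartheta|\xi|\rho_\e(\xi)$. For
$|\e\xi|\le\vartheta$ this follows from $|\sigma(t)-t|\le Ct^2$. For $|\e\xi|>\vartheta$ it
follows from $|\sigma(\e l\cdot\xi)|\le C\rho_\e(\xi)$. So the first term is bounded by
$C_\vartheta\|\rho_\e Du\|$ if $|\alpha|=m-1$. If $|\alpha|<m-1$, it is bounded by
$C_\vartheta\e\|u\|_{H^m}$, because $\rho_\e(\xi)\le\e|\xi|$. \hfill$\Box$

\begin{lemma}\label{lem32}
For $u\in H^m(\rd)$ and $\eta\in(0,1)$,
\begin{gather}
\|\rho_\e Du\|\le\eta\|Du\|+C_\eta\|\A_\e u\|_-,\label{3.6}\\
|(a_\e Du,D(1-S)u)|\le C_\vartheta\|\A_\e u\|_-\|Du\|.\label{3.7}
\end{gather}
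If $m=1$, then also
\begin{equation}\label{3.8}
(\hat a\n Su,\n Su)\le(1+C\vartheta)(a_\e\n u,\n u).
\end{equation}
\end{lemma}
\doc
Let $P$ be the periodic multiplier given by the indicator of $\{\rho_\e\ge\eta\}$. On this
set $|\e\xi|\ge\eta$. Hence
\[
\mu\|DPu\|^2\le(\A_\e u,Pu)\le\|\A_\e u\|_-\|Pu\|_+\le C_\eta\|\A_\e u\|_-\|DPu\|,
\]
and (\ref{3.6}) follows since $\rho_\e$ is bounded. Estimate (\ref{3.7}) follows from
$\|(1-S)u\|_+\le C_\vartheta\|Du\|$.

For (\ref{3.8}), rescale to $\e=1$. For $|\xi|\le\vartheta$, write $u_\xi=\hat u(\xi)+w$, where
$w$ has mean zero. The field $(\n+i\xi)u_\xi$ differs from $i\xi\otimes\hat u(\xi)+\n w$ by
$i\xi\otimes w$, whose $L^2(Y)$-norm is at most $\vartheta\|(\n+i\xi)u_\xi\|_{L^2(Y)}$. It remains
to apply (\ref{2.2}) with $\zeta=i\xi\otimes\hat u(\xi)$ and to integrate in $\xi$. \hfill$\Box$

\section{Resolvent estimates on the spectrum}

Here we prove Theorem \ref{th1}. In Sections 4, 5.1 and 5.2 the constants depend on $a$
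only through $\mu$.

{\bf 4.1. Preliminaries.} For $u\in\dom A_\e$ and $\lambda\ge0$, put
\[
f=(A_\e-\lambda)u,\qquad g=N_\e u,\qquad Q=\|Du\|+k^{1-m}\|f\| .
\]
Then $(\A_\e-\lambda)u=f+g$ in $\rd$. We have $\|u\|_{H^m}\le C\|Du\|$ and
$\lambda\|u\|^2\le C\|Du\|^2+\|f\|\,\|u\|$. Together with $k^{m-1}|\xi|\le k^m+|\xi|^m$, this gives
\begin{equation}\label{4.1}
k^m\|u\|+k^{m-1}\|u\|_{H^1}\le CQ .
\end{equation}

Let $B$ be a ball. We call $l\in\Z^d\setminus\{0\}$ {\it inward in $B$} if $l\cdot\nu\le0$
almost everywhere on $\pa\Om\cap B$. An inward vector is {\it transversal} if, in addition,
$|x-x'+tl|\ge c|t|$ for all $x,x'\in\pa\Om\cap B$ and $t\in\R$, with some $c>0$. Since $\pa\Om$
is locally a Lipschitz graph, each boundary point is the centre of a ball in which all
lattice vectors from some open cone are transversal.

{\bf 4.2. The boundary term.} The next lemma is the main step. It plays the role of the
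sign of the boundary integral in the Rellich identity.

\begin{lemma}\label{lem41}
Let $l$ be inward in $B$, let $\psi\in C_0^\infty(B)$ be real, and put
\[
X=\e^{-1}\|\beta_l\psi g\|_-^2,\qquad Z=\e\|Du\|^2+\e^{2m-1}\|f\|^2 .
\]
If $\e k$ is small enough, depending on $l$, then
\begin{equation}\label{4.2}
cX-CZ\le-\re(g,\psi\n_l\psi u)\le CX+CZ .
\end{equation}
If $l$ is transversal, then also $\e^{-1}\|\psi g\|_-^2\le CX$.
\end{lemma}
\doc
The distribution $\pa_l1_\Om=-(l\cdot\nu)\,dS$ is nonnegative in $B$, so $1_\Om$ does not
decrease along $l$ in $B$. Therefore, for $p\ge0$, the function $\psi\tau_l^p\psi u$ vanishes
almost everywhere outside $\Om$ and belongs to $H_0^m(\Om)$. By (\ref{3.2}),
$(g,\psi(\beta_l^2+\e\n_l)\psi u)=0$. In other words,
\begin{equation}\label{4.3}
-(g,\psi\n_l\psi u)=\e^{-1}(G,w),\qquad G=\beta_l\psi g,\quad w=\beta_l\psi u .
\end{equation}
Since $\beta_l$ commutes with $\A_\e$,
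\[
(\A_\e-\lambda)w=G+r,\qquad r=\beta_l\psi f+D^*a_\e\beta_l[D,\psi]u+\beta_l[D^*,\psi]a_\e Du .
\]
The two commutators have order $m-1$. Moreover, $|\beta(\e l\cdot\xi)|\le C\e|\xi|$ and
$\|\varphi\|_{H^{m-1}}\le C\e\|\varphi\|_+$. It follows that
\[
\|r\|_-\le C(\e^m\|f\|+\e\|Du\|)\le C(\e Z)^{1/2}.
\]

The spectrum of $w$ lies in $\{|\xi|\ge(\e|l|)^{-1}\}$. So $\|w\|_+\le C\|Dw\|$, and
$((\A_\e-\lambda)w,w)\ge c\|w\|_+^2$ when $\e^{2m}\lambda$ is small. Also
$\|(\A_\e-\lambda)w\|_-\le C\|w\|_+$. Hence the three quantities
$(G+r,w)$, $\|w\|_+^2$ and $\|G+r\|_-^2$ are comparable. Writing $(G,w)=(G+r,w)-(r,w)$, we get
\[
c\|G\|_-^2-C\|r\|_-^2\le\re(G,w)\le C\|G\|_-^2+C\|r\|_-^2 .
\]
By (\ref{4.3}), this is (\ref{4.2}).

Now let $l$ be transversal. For $p\ne0$, the support of $\tau_l^p\psi g$ is at distance at
least $c\e$ from that of $\psi g$. Take a cut-off function $\varphi$ with
$|\n^j\varphi|\le C\e^{-j}$, equal to 1 near $\supp\psi g$ and to 0 near all these translates.
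Then $\varphi\beta_l^2\psi g=b_0\psi g$. Multiplication by $\varphi$ is bounded in the norms
$\|\cdot\|_\pm$ uniformly in $\e$, so $\|\psi g\|_-\le C\|G\|_-$. \hfill$\Box$

\medskip
{\bf 4.3. Proof of Theorem \ref{th1}.} We proceed in three steps.

1$^\circ$ Take finitely many real functions $\psi$ whose sum is 1 near $\pa\Om$, each
supported in a ball with a transversal vector $l$. For $M=\psi\n_l\psi$, (\ref{3.3}) and
(\ref{3.4}) give
\[
-\re(g,Mu)=\re(f,Mu)-\re(a_\e Du,[D,M]u)\le C\|f\|\,\|u\|_{H^1}+C\|Du\|^2 .
\]
Applying Lemma \ref{lem41} and summing over $\psi$, we obtain
\begin{equation}\label{4.4}
[u]_{\pa\Om}^2\le C\big(\|Du\|^2+\|f\|\,\|u\|_{H^1}+\e^{2m-1}\|f\|^2\big).
\end{equation}
By (\ref{4.1}) and $\e k\le1$, the right-hand side is at most $CQ^2$. This proves (\ref{2.6}).
Since $\A_\e u=\lambda u+f+g$ and $k\ge1$, we also have
\begin{equation}\label{4.5}
Z+\|\A_\e u\|_-^2\le C\e k\,Q^2 .
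\end{equation}

2$^\circ$ We claim that there are finitely many balls $B_j$, real functions
$\psi_j\in C_0^\infty(B_j)$ and vectors $l_j\in\Z^d\setminus\{0\}$ such that
\begin{equation}\label{4.6}
\sum_j\psi_j^2(x)\,l_j=x-x_0\quad\text{near }\overline\Om,
\end{equation}
and each $j$ is of one of the following two kinds:

(a) $l_j$ is inward in $B_j$;

(b) $-l_j$ is inward in $B_j$, and $B_j\cap\pa\Om\subset\Gamma$.

Let $z\in\Om\cup\Gamma$. Choose a ball about $z$ that meets $\pa\Om$ only in $\Gamma$, and a
basis $l^1,\dots,l^d$ of $\rd$ consisting of vectors inward in this ball. If
$x-x_0=\sum c_i(x)l^i$, then $x-x_0=\sum(c_i(x)+K)l^i+\sum K(-l^i)$, and all coefficients are
positive in the ball for large $K$.

Let $z\in\pa\Om\setminus\Gamma$. By (G), $(z-x_0)\cdot\nu\le-c_0/2$ almost everywhere on $\pa\Om$
near $z$. So there is a basis of inward vectors whose open positive cone contains $z-x_0$.
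In a small ball about $z$, the coefficients of $x-x_0$ in this basis are positive.

Now take a finite subcover of $\overline\Om$ and subordinate smooth functions $\theta$ with
$\sum\theta^2=1$ near $\overline\Om$. Multiplying each $\theta$ by the square roots of the
corresponding coefficients gives (\ref{4.6}).

3$^\circ$ From now on,
\[
M=\sum_j\psi_j\n_{l_j}\psi_j,\qquad M^0=\sum_j\psi_j\pa_{l_j}\psi_j .
\]
By (\ref{4.6}), $M^0=(x-x_0)\cdot\n+d/2$ and $[D,M^0]=mD$ in $\Om$. Since $Du=0$ outside
$\Om$, (\ref{3.3}), (\ref{3.5}) and (\ref{3.7}) with $\vartheta=1$ yield
\[
\big|\re(f+g,Mu)-m(a_\e Du,Du)\big|\le C\|Du\|\big(\e\|Du\|+\|\rho_\e Du\|+\|\A_\e u\|_-\big).
\]
By Lemma \ref{lem41}, a term of kind (a) contributes at most $CZ$ to $\re(g,Mu)$. A term of
kind (b) contributes at most $C\e^{-1}\|\psi_jg\|_-^2+CZ\le C[u]_\Gamma^2+CZ$. Using
(\ref{3.6}) and (\ref{4.5}), we conclude that for every $\eta>0$ there is $\delta(\eta)>0$ such
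that
\begin{equation}\label{4.7}
m(a_\e Du,Du)\le\re(f,Mu)+C[u]_\Gamma^2+\eta Q^2\qquad\text{if }\e k\le\delta(\eta).
\end{equation}
Here $C$ is independent of $\eta$, and $M$ is independent of $\lambda$. Finally,
$|(f,Mu)|\le Ck^{1-m}\|f\|Q$ by (\ref{3.4}) and (\ref{4.1}). Taking $\eta$ small and using
(\ref{4.1}) once more, we arrive at (\ref{2.5}). \hfill$\Box$

\section{Estimates for traces}

The seminorm (\ref{2.3}) measures the Cauchy data of $u$ in a weak norm. To prove Theorem
\ref{th2}, we show that these data control the energy in a boundary strip of width $\e$.

{\bf 5.1. The Cauchy problem in a half-space.}

\begin{lemma}\label{lem51}
There are $\delta,C>0$ such that the following holds for every unit vector $e\in\rd$, every
$t_0\in\R$ and $\e k\le\delta$. If $v\in H^m(\rd)$ vanishes for $x\cdot e<t_0$, then
\[
\int_{x\cdot e<t_0+3\e}|Dv|^2\,dx\le C\|(\A_\e-\lambda)v\|_-^2 .
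\]
\end{lemma}
\doc
Rescale to $\e=1$, so that $0\le\lambda\le\delta^{2m}$. Write $\xi=\xi'+te$ with $\xi'\perp e$.
We shall construct a periodic multiplier that cancels the singularities of
$(\A(\xi)-\lambda)^{-1}$ and does not change $v$ in the strip.

The compression of $\A(\xi)-\lambda$ to periodic functions of mean zero is invertible for all
small complex $\xi$ and $\lambda$. Its Schur complement $\Sigma(\xi,\lambda)$ on the constants
is a bounded holomorphic $n\times n$ matrix. With $P=\det\Sigma$, we have
\begin{equation}\label{5.1}
\|(\A(\xi)-\lambda)^{-1}\|_{H^{-m}_{\rm per}\to H^m_{\rm per}}\le C|P(\xi,\lambda)|^{-1}.
\end{equation}
For real $\xi$ and $c\in\C^n$, the number $\Sigma(\xi,0)c\cdot c$ is the minimum of
$(\A(\xi)w,w)_{L^2(Y)}$ over all $w$ with mean $c$. By (\ref{3.1}),
$\mu|\xi|^{2m}\le\Sigma(\xi,0)\le\mu^{-1}|\xi|^{2m}$. Hence
\[
P(te,0)=c(e)t^J+O(|t|^{J+1}),\qquad J=2mn,\quad c(e)\ge\mu^n,
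\]
uniformly in $e$.

Choose $r_1\le1$ so that $|P(te,0)|\ge\mu^n|t|^J/2$ for complex $|t|\le r_1$. Then choose
$r_0\le r_1$ so that $|P(\xi'+te,\lambda)-P(te,0)|\le\mu^nr_1^J/4$ for $|t|=r_1$ and
$|\xi'|,|\lambda|\le r_0$. We take $\delta^{2m}=\mu r_0^{2m}/2$. By Rouch\'e's theorem,
$t\mapsto P(\xi'+te,\lambda)$ has $J$ zeros in the disc $|t|<r_1$. Let
$t_1(\xi')\le\dots\le t_J(\xi')$ be their real parts; these are continuous in $\xi'$. Dividing
out the zeros and using the minimum modulus principle, we get
\begin{equation}\label{5.2}
|P(\xi,\lambda)|\ge c\prod_{j=1}^J|t-t_j(\xi')|\qquad\text{for real }\xi,\ |\xi|\le r_0 .
\end{equation}

Fix $\theta\in C_0^\infty(3,4)$ with $\int\theta=1$, and let $\Theta(t)=\int\theta(s)e^{-ist}ds$. Put
\[
b(\xi)=\prod_{j=1}^J\big(1-\Theta(t-t_j(\xi'))\big)\ \text{ if }|\xi'|\le r_0,\qquad
b(\xi)=1\ \text{ otherwise},
\]
and $p(\xi)=\prod_{q\in\Z^d}b(\xi+2\pi q)$. The points $\xi+2\pi q$ that lie in the cylinder
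$|\xi'|\le r_0$ have $t$-coordinates at mutual distances greater than 1. Also
$|b-1|\le C(1+|t|)^{-2}$. So the product converges absolutely, its partial products are
uniformly bounded, $p$ is periodic, and $|p|\le C|b|$.

For $|\xi|\le r_0$ we have $|p(\xi)|\le C|P(\xi,\lambda)|$ by (\ref{5.2}), since $\Theta(0)=1$.
On the rest of $[-\pi,\pi]^d$, the inverse in (\ref{5.1}) is uniformly bounded by (\ref{3.1}) and
the choice of $\delta$. The Floquet decomposition now gives
\[
\|p(-i\n)v\|_{H^m}\le C\|(\A_1-\lambda)v\|_{H^{-m}} .
\]
For fixed $\xi'$, each factor $1-\Theta$ in $p$ acts in the variable $x\cdot e$ as the identity
minus a convolution with a function supported in $(3,4)$. The partial products converge
strongly. Thus $p(-i\n)v=v$ for $x\cdot e<t_0+3$, and the lemma follows. \hfill$\Box$

\medskip
{\bf 5.2. Energy in a boundary strip.} Let $\Om_r=\{x\in\Om:\dist(x,\pa\Om)<r\}$.

\begin{lemma}\label{lem52}
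Let $\pa\Om\in C^2$. There are $\delta,C>0$ such that, whenever $r/\e$ is a positive
integer and $rk\le\delta$,
\begin{equation}\label{5.3}
r^{-1}\int_{\Om_r}|Du|^2\,dx\le CQ^2,\qquad
r^{2m-1}\int_{\Om_r}|A_\e u|^2\,dx\le C\,rk\,Q^2 .
\end{equation}
\end{lemma}
\doc
The coefficient $a_\e$ is also $r$-periodic, with the same $\mu$. So we may assume $r=\e$.

Let $h=c\e^{1/2}$. Cover $\Om_\e$ by balls $B(z_i,h)$, $z_i\in\pa\Om$, such that the balls
$B_i=B(z_i,2h)$ have bounded overlap. For small $c$, the set $\pa\Om\cap B_i$ lies within
distance $\e$ of the tangent plane at $z_i$. Take $\varphi_i\in C_0^\infty(B_i)$ equal to 1 on
$B(z_i,h)$, with $|\n^j\varphi_i|\le Ch^{-j}$. Put $e=-\nu(z_i)$ and choose $l\in\Z^d$ with
$l\cdot e\ge3$ and $|l|\le C$. The function $v=(1-\tau_l)\varphi_iu$ vanishes for
$(x-z_i)\cdot e<-\e$. It coincides with $u$ on $\Om_\e\cap B(z_i,h)$, where $(x-z_i)\cdot e<2\e$.
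Furthermore,
\[
(\A_\e-\lambda)v=(1-\tau_l)\varphi_i(f+g)+D^*a_\e(1-\tau_l)[D,\varphi_i]u+(1-\tau_l)[D^*,\varphi_i]a_\e Du .
\]
Since $u$ vanishes on a fixed portion of $B_i$, we have
$\|\n^ju\|_{L^2(B_i)}\le Ch^{m-j}\|Du\|_{L^2(B_i)}$. Since also
$\|(1-\tau_l)z\|\le C\e\|\n z\|$, the last two terms have $\|\cdot\|_-$-norms at most
$C\e h^{-1}\|Du\|_{L^2(B_i)}$. By duality and bounded overlap,
$\sum_i\|\varphi_i(f+g)\|_-^2\le C\|f+g\|_-^2$. Lemma \ref{lem51} and (\ref{2.6}) give
\[
\int_{\Om_\e}|Du|^2\,dx\le C\|f+g\|_-^2+C\e\|Du\|^2\le C\e Q^2 .
\]
This is the first estimate. The second follows from it, since $A_\e u=f+\lambda u$ and
$\|u\|_{L^2(\Om_\e)}\le C\e^m\|Du\|_{L^2(\Om_\e)}$. \hfill$\Box$

\medskip
{\bf 5.3. Smooth data.} Assume (S). The local $H^{m+1}$-estimate for the Dirichlet problem
(see \cite[Ch.~4]{N}) and the trace inequality, applied in balls of radius $\e$, give
\begin{equation}\label{5.4}
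\|Du\|^2_{L^2(\pa\Om)}\le C\e^{-1}\int_{\Om_\e}\big(|Du|^2+\e^{2m}|A_\e u|^2\big)\,dx,
\qquad u\in\dom A_\e .
\end{equation}
Define the boundary moment $B_\e u$ by $B_\e u\cdot c=a_\e Du\cdot(\nu^{\otimes m}\otimes c)$,
$c\in\C^n$. On $\pa\Om$ we have $Du=\nu^{\otimes m}\otimes\pa_\nu^mu$, so
$\mu|Du|\le|B_\e u|\le\mu^{-1}|Du|$. For $\varphi\in H^m(\Om)\cap H_0^{m-1}(\Om)$, one
integration by parts and the density of $C_0^\infty(\Om)$ in $H_0^{m-1}(\Om)$ yield
\begin{equation}\label{5.5}
\int_\Om(a_\e Du\cdot D\varphi-A_\e u\cdot\varphi)\,dx=\int_{\pa\Om}B_\e u\cdot\pa_\nu^{m-1}\varphi\,dS .
\end{equation}

For $m\ge2$, the reaction $N_\e u$ contains other forces besides this moment. The next lemma
allows us to discard them.

\begin{lemma}\label{lem53}
For every $\eta>0$ there are integers $K\ge8$, $s\ge1$ and numbers $C_\eta,\e_0>0$ such that,
for $\e\le\e_0$, $r=s\e$, $z\in\pa\Om$ and $u\in\dom A_\e$,
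\[
\int_{B(z,2r)}|Du|^2\le\frac{\eta}{K^d}\int_{B(z,Kr)}|Du|^2
+C_\eta r\int_{\pa\Om\cap B(z,Kr)}|Du|^2+C_\eta r^{2m}\int_{B(z,Kr)}|A_\e u|^2 .
\]
\end{lemma}
\doc
Fix $K$, and suppose that the inequality fails for $s=C_\eta=j$, $\e_0=j^{-2}$ and every $j$.
Move $z$ to the origin and rescale $r$ to 1. We obtain domains $\Om^j$, coefficients
$a_j(x)=a(jx+y_j)$ and functions $u_j$ with
\[
\int_{B(0,2)}|Du_j|^2=1,\qquad\int_{B(0,K)}|Du_j|^2\le K^d/\eta .
\]
In $B(0,K)$, both $D^*a_jDu_j$ on $\Om^j$ and the trace of $Du_j$ on $\pa\Om^j$ tend to zero in
$L^2$. Along a subsequence, the signed distances $\varrho_j$ to $\pa\Om^j$ converge in $C^m$ to a
linear function, and $u_j\rightharpoonup u$ in $H^m(B(0,K))$. The limit $u$ vanishes outside a
half-ball $B^+$. By (H), applied inside $B^+$, we have $a_jDu_j\rightharpoonup\hat aDu$ and
$D^*\hat aDu=0$ in $B^+$. Boundary regularity for constant coefficients gives
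\[
|\n Du|^2\le CK^{-2}/\eta\quad\text{in }B^+\cap B(0,K/2).
\]

Take $\varphi=\varrho_j^{m-1}\theta$, $\theta\in C_0^\infty(B(0,K))$, in (\ref{5.5}) and pass to
the limit. The boundary moment of $u$, and hence $Du$, vanishes on the flat part of $\pa B^+$.
Therefore $\|u\|^2_{H^{m-1}(B(0,4))}\le CK^{-2}/\eta$. By the Caccioppoli inequality and the
strong convergence of $u_j$ in $H^{m-1}$,
\[
1\le C\|u\|^2_{H^{m-1}(B(0,4))}\le CK^{-2}/\eta,
\]
where $C$ is independent of $K$. For large $K$ this is a contradiction. \hfill$\Box$

\medskip
{\bf 5.4. Proof of Theorem \ref{th2}.} The analogue of (\ref{2.6}) follows from (\ref{5.3}) and
(\ref{5.4}). For the analogue of (\ref{2.5}), it suffices to prove that
\begin{equation}\label{5.6}
m(a_\e Du,Du)\le\re(f,Mu)+C_\eta\|Du\|_{L^2(\Gamma)}^2+\eta Q^2\qquad\text{if }\e k\le\delta(\eta),
\end{equation}
where $M$ is built as in Section 4.3 with some step $r=s(\eta)\e$ in place of $\e$. If $m=1$,
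this holds with $s=1$ by (\ref{4.7}) and (\ref{2.4}).

Let $m\ge2$. Choose a relatively open set $\Gamma'\supset\Gamma_0$ whose closure lies in
$\Gamma$, and take $K$ and $r$ from Lemma \ref{lem53}. Let $U$ be the $r$-neighbourhood of
$\Gamma'$, and let $[u]_{\Gamma',r}$ be the seminorm (\ref{2.3}) with $r$ in place of $\e$.
Multiplying the test function in (\ref{2.3}) by a cut-off supported in $U$, we get
\[
[u]^2_{\Gamma',r}\le Cr^{-1}\int_U\big(|Du|^2+r^{2m}|A_\e u|^2\big)\,dx .
\]
Cover $U$ by the balls $B(z_i,2r)$, where $\{z_i\}$ is a maximal $r$-separated subset of
$\Gamma'$. For small $\e$, the balls $B(z_i,Kr)$ overlap at most $CK^{d-1}$ times and meet
$\pa\Om$ only in $\Gamma$. Summing the inequalities of Lemma \ref{lem53} and using (\ref{5.3})
in $\Om_{Kr}$, we obtain
\[
[u]^2_{\Gamma',r}\le C_\eta\|Du\|^2_{L^2(\Gamma)}+(C\eta+C_\eta\e k)Q^2 .
\]
Now apply (\ref{4.7}) with the set $\Gamma'$ and the period $r$. Its constant $C$ does not
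depend on $s$ or $\eta$, so (\ref{5.6}) follows after renaming $\eta$.

For a normalized eigenfunction, $f=0$, $\lambda\ge c$, and $\|Du\|^2$ is comparable to
$\lambda$. This gives the last assertion. \hfill$\Box$

\section{Observability and control}

{\bf 6.1. Proof of Theorem \ref{th3}.} We treat the seminorms $[u]$. The proof for traces is
the same, with Theorem \ref{th2} and (\ref{5.6}) in place of Theorem \ref{th1} and (\ref{4.7}).

Put $\Lambda=(\delta/\e)^{2m}$. We may assume that $\HH_\e(\delta)\ne\{0\}$. Then
$\Lambda\ge c$, and so $\e k\le C\delta$ for all $\lambda\in[0,2\Lambda]$.

1$^\circ$ Let $\eta>0$. If $\delta$ is small enough, then for all $w\in\HH_\e(\delta)$ and
{\it all} $\lambda\ge0$, with $f=(A_\e-\lambda)w$,
\begin{gather}
[w]_{\pa\Om}^2\le C(\|Dw\|^2+\|f\|^2),\label{6.1}\\
(A_\e w,w)\le\re(f,Mw)+C_\eta[w]_\Gamma^2+\eta(\|Dw\|^2+\|f\|^2).\label{6.2}
\end{gather}
For $\lambda\le2\Lambda$ these follow from (\ref{2.6}) and (\ref{4.7}). For $\lambda>2\Lambda$ they
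follow from the case $\lambda=0$, because then $\|A_\e w\|\le\|f\|$ and
$\re(A_\e w,Mw)=\re(f,Mw)$.

We also claim that, for small $\delta$,
\begin{equation}\label{6.3}
\|Mw\|_{L^2(\Om)}\le(T_0/2+\eta)(A_\e w,w)^{1/2}+C_\eta\|w\|,\qquad w\in\HH_\e(\delta).
\end{equation}
For $m\ge2$, use (\ref{3.4}) and interpolation. For $m=1$, we have
$\e\|A_\e w\|\le C\delta\|\n w\|$, so (\ref{4.4}) with $\lambda=0$ gives
$\|\A_\e w\|_-^2\le C\delta\|\n w\|^2$. By the definition of $R$ and (\ref{3.8}),
\[
\|M^0Sw\|_{L^2(\Om)}\le R(1+C\vartheta)(A_\e w,w)^{1/2}+C\|w\| .
\]
Choose $\vartheta$ small and then $\delta$ small. Then (\ref{3.5}) and (\ref{3.6}) yield (\ref{6.3}).

2$^\circ$ Let $u$ solve (\ref{2.7}) and let $\chi\in C_0^\infty(\R)$ be real. Then$(\pa_t^2+A_\e)(\chi u)=2\chi'u'+\chi''u$. We take the Fourier transform in $t$, apply
(\ref{6.1}) and (\ref{6.2}) with $\lambda=\omega^2$ at each frequency $\omega$, and integrate in
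$\omega$. With $\chi=1$ on $[0,T]$, (\ref{6.1}) gives the upper bound in (\ref{2.8}). Since
$\re(u,Mu)=0$, (\ref{6.2}) gives
\[
\int\chi^2(A_\e u,u)\,dt\le\int(\chi^2)'\,\re(u',Mu)\,dt+C_\eta\int\chi^2[u]_\Gamma^2\,dt+C_\chi\eta E .
\]
Let $E_{-1}=\|u\|^2+\|A_\e^{-1/2}u'\|^2$; this quantity is also conserved. The identity
$\frac12(\|u\|^2)''=\|u'\|^2-(A_\e u,u)$ shows that the left-hand side is at least
$\frac12E\int\chi^2dt-C_\chi E_{-1}$. By (\ref{6.3}),
$|(u',Mu)|\le(T_0/4+\eta)E+C_\eta E_{-1}$.

Fix $T'\in(T_0,T)$ and $\chi\in C_0^\infty(0,T')$ with $0\le\chi\le1$, $\int\chi^2dt>T_0$ and
$\int|(\chi^2)'|dt=2$. Then fix $\eta$ small, and finally $\delta$. We obtain
\begin{equation}\label{6.4}
E\le C\int_0^{T'}[u]_\Gamma^2\,dt+C_1E_{-1}.
\end{equation}

3$^\circ$ It remains to remove $E_{-1}$. Suppose that there are $\e_j$ and solutions $u_j$ with
$E=1$ and $\int_0^T[u_j]_\Gamma^2dt\to0$. Write $u_j=\sum_\omega e^{i\omega t}u_{j,\omega}$, where
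$A_{\e_j}u_{j,\omega}=\omega^2u_{j,\omega}$. Let $\mm_j$ be the measure on $\R$ with mass
$2\omega^2\|u_{j,\omega}\|^2$ at $\omega$. It has total mass $E=1$, and
$E_{-1}=\int\omega^{-2}d\mm_j$.

By the minimax principle, these measures vanish in a fixed neighbourhood of 0, and the number
of their atoms in any bounded interval is bounded uniformly in $j$. So a subsequence
converges, on continuous functions vanishing at infinity, to an atomic measure $\mm$ with
locally finite support. By (\ref{6.4}), $\mm\ne0$.

For $\theta\in C_0^\infty(0,T-T')$, put
\[
\tilde\theta(\omega)=\int\theta(s)e^{i\omega s}ds,\qquad v_j(t)=\int\theta(s)u_j(t+s)\,ds .
\]
The solution $v_j$ corresponds to the measure $|\tilde\theta|^2\mm_j$, and
$\int_0^{T'}[v_j]_\Gamma^2dt\to0$. Hence (\ref{6.4}) gives
\begin{equation}\label{6.5}
\int|\tilde\theta|^2\,d\mm\le C_1\int|\tilde\theta|^2\omega^{-2}\,d\mm .
\end{equation}
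Since exponentials are linearly independent, $\tilde\theta$ can be prescribed at any finite set
of points. Suppose that $\mm$ has an atom with $\omega^2>2C_1$. Let $\tilde\theta$ be 1 at this
atom and 0 at all atoms with $\omega^2\le2C_1$. This contradicts (\ref{6.5}). So $\mm$ has
finitely many atoms.

Now let $\tilde\theta$ be 1 at one atom $\omega_0$ and 0 at the others. Then, uniformly in $t$,
\[
\|(A_{\e_j}-\omega_0^2)v_j(t)\|^2\le\int|\tilde\theta|^2\frac{(\omega^2-\omega_0^2)^2}{\omega^2}\,d\mm_j\to0 .
\]
The part of $v_j$ with $\omega\omega_0<0$ has energy tending to zero. Hence
$(A_{\e_j}v_j(t),v_j(t))\to\mm(\{\omega_0\})/2>0$, also uniformly in $t$. For large $j$ we have
$\omega_0^2\le2(\delta/\e_j)^{2m}$, so (\ref{2.5}) applies with $\lambda=\omega_0^2$. It gives
$[v_j(t)]_\Gamma\ge c>0$ for all $t$, a contradiction. \hfill$\Box$

\medskip
{\bf 6.2. Proof of Theorem \ref{th4}.} In accordance with (\ref{5.5}), problem (\ref{2.9}) means
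that
\begin{equation}\label{6.6}
\frac d{dt}\big((y',u)-(y,u')\big)=-\int_\Gamma v\cdot B_\e u\,dS
\end{equation}
for every solution $u$ of (\ref{2.7}) that is a finite sum of eigenmodes. Thus $y(T)$ and
$y'(T)$ are orthogonal to $\HH_\e(\delta)$ if and only if
\[
\int_0^T\!\!\int_\Gamma v\cdot B_\e u\,dS\,dt=(y_1,u(0))-(y_0,u'(0))
\]
for all solutions $u$ with values in $\HH_\e(\delta)$. Put
$\mathcal X=L^2(\Om)\times H^{-m}(\Om)$. By Theorem \ref{th3}, the right-hand side is bounded by
$C\|(y_0,y_1)\|_{\mathcal X}\|B_\e u\|_{L^2((0,T)\times\Gamma)}$. The Riesz theorem gives (i).

For (ii), note two facts. First, the free evolution is bounded in $\mathcal X$ uniformly in
$\e$, because $\|A_\e^{-1/2}\cdot\|$ is uniformly equivalent to the norm of $H^{-m}(\Om)$.
Second, Theorem \ref{th3} with $a=\hat a$ and $\e\to0$ shows that the final state of the
homogenized problem depends continuously on $(y_0,y_1,v)\in\mathcal X\times L^2$.

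Given $\eta>0$, approximate $(y_0,y_1,v)$ within $\eta$ by smooth compactly supported data
$(\tilde y_0,\tilde y_1,\tilde v)$. Let $\varrho\in C^{m+1}$ coincide with the signed distance
near $\pa\Om$. The boundary data have the extension $\varrho^{m-1}\tilde v/(m-1)!$, which is smooth
in $t$ with values in $H^m(\Om)$. Subtracting it and integrating by parts in $t$ in the energy
identity, we see that the solutions $\tilde y_\e$ are bounded in
$L^\infty(0,T;H^m(\Om))\cap W^{1,\infty}(0,T;L^2(\Om))$. Applying (H) to
$\int\theta(t)\tilde y_\e(t)\,dt$, $\theta\in C_0^\infty(0,T)$, we find that they converge weakly
to the homogenized solution. By the Arzel\`a--Ascoli theorem and the compactness of the
embedding $H^m(\Om)\times L^2(\Om)\subset\mathcal X$, the final states converge strongly in
$\mathcal X$.

Therefore, for small $\e$, the control $\tilde v$ takes the original data $(y_0,y_1)$ to a state
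of norm at most $C\eta$. Run this state back to $t=0$ by the free evolution and apply (i). We
get an additional control of norm at most $C\eta$ that cancels the projection of this state
onto $\HH_\e(\delta)$. The total control is within $C\eta$ of $v$. Letting $\eta\to0$
sufficiently slowly as $\e\to0$ proves (ii). \hfill$\Box$

\section{Some remarks}

\indent{\bf Remark 1.} The condition $\e k\le\delta$ in (\ref{2.5}) cannot be replaced by
$\e k\le C$ with an arbitrary $C$. The obstruction is a Bloch wave with zero group velocity;
compare \cite{ABR}, \cite{CZ}.

Take $n=1$ and $a(y)=(1+\kappa\cos2\pi y_1)I$. At $\xi_0=(\pi,0,\dots,0)$ and $\kappa=0$, the
lowest eigenvalue of $\A(\xi_0)$ is double. The perturbation couples the modes $e^{\pm i\pi y_1}$
and splits this eigenvalue at first order. Thus, for small $\kappa\ne0$, the lowest eigenvalue
$\lambda_1(\xi)>0$ is simple near $\xi_0$, with a smooth eigenfunction $w(y,\xi)$. As $\lambda_1$
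is even and periodic, $\n\lambda_1(\xi_0)=0$. For $0\not\equiv\theta\in C_0^\infty(\Om)$, put
\[
u(x)=e^{i\xi_0\cdot x/\e}\Big(w(x/\e,\xi_0)\theta(x)-i\e\sum_j\pa_{\xi_j}w(x/\e,\xi_0)\pa_j\theta(x)\Big),
\qquad\lambda=\e^{-2m}\lambda_1(\xi_0).
\]
The eigenvalue equation and its $\xi$-derivative cancel the two leading terms of
$(A_\e-\lambda)u$. Hence $\|(A_\e-\lambda)u\|\le C\e^{2-2m}$, while $\|u\|\ge c$ and $N_\e u=0$. The
left-hand side of (\ref{2.5}) is of order $\e^{-m}$, and the right-hand side is $O(\e^{1-m})$.

{\bf Remark 2.} For the wave equation, the same example shows that Theorem \ref{th3} fails
for large $\delta$, whatever $T$ is. Let $m=1$ and $\pa\Om\in C^2$. Let $\Pi$ be the spectral
projection of $A_\e$ onto $[0,2\lambda]$, and put
\[
U(t)=\cos(tA_\e^{1/2})\Pi u,\qquad W(t)=U(t)-\cos(t\lambda^{1/2})u .
\]
Since $\|(A_\e-\lambda)u\|\le C$, the spectral theorem gives $\|\n W\|+\e\|A_\e W\|\le C(1+|t|)$.
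The functions $U$ and $W$ coincide near $\pa\Om$. So (\ref{5.4}) yields
$\int_0^T\|\n U\|^2_{L^2(\pa\Om)}dt\le C_T\e^{-1}$, whereas the energy of $U$ is at least
$c\e^{-2}$. For $m\ge2$ we claim sharpness only for the stationary estimate.

{\bf Remark 3.} Without (S), the duality argument of Section 6.2 applies with $N_\e u$ in place
of $B_\e u$. It produces a function $\varphi(t)\in H^m(\rd)$ with
$\e\int_0^T\|\varphi\|_+^2dt\le C\|(y_0,y_1)\|^2_{\mathcal X}$, whose Dirichlet data vanish
outside $\Gamma$ and serve as the control. For $m=1$ the trace of $\varphi$ is bounded in
$L^2((0,T)\times\Gamma)$. Thus, for wave equations, Theorem \ref{th4}(i) holds with measurable
coefficients in any bounded Lipschitz domain.

{\bf Remark 4.} Several ingredients come from earlier work. A difference over a period was
used in place of a derivative in Rellich estimates by Kenig and Shen \cite{KS}, following
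Dahlberg, for second-order equations with $\lambda=0$. Inward translations were used as test
functions in Lipschitz domains by Savar\'e \cite{Sa}. The multiplier $(x-x_0)\cdot\n$,
condition (G) and the duality between observation and control are classical \cite{R}, \cite{L}.
Step 2$^\circ$ of Section 6.1 follows Burq and Zworski \cite{BZ}. Step 3$^\circ$ combines the
compactness argument of \cite{BLR} with time averaging in the spirit of Haraux \cite{H}. The
new ingredients are the multiplier (\ref{3.2}), whose symmetric part is coercive for
$\A_\e-\lambda$ throughout the range $\e k\le\delta$, and the periodic multiplier of Lemma
\ref{lem51}.

{\bf Remark 5.} We have not determined the best $\delta$. We also leave open whether, for
scalar wave equations, (G) can be replaced by the geometric control condition of \cite{BLR}
for the homogenized operator.

\end{document}
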